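\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\eps{\varepsilon}

\title[Wilson loops and Calabi--Yau periods]{Null polygonal Wilson loops
and Calabi--Yau periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar null polygonal Wilson loop of a four-dimensional gauge
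theory, summed over all Feynman diagrams, is not of mixed Tate type. At five loops
and with twelve or more sides, its differential module has the Picard--Fuchs system
of a non-isotrivial elliptic curve as a composition factor. In $\cN=4$ super
Yang--Mills theory this Wilson loop is the dual form of the MHV amplitude, so the
result disproves, in that form, the conjecture that MHV amplitudes are multiple
polylogarithms to all orders. More generally, at $2m+1$ loops and with at least
$4m+4$ sides one finds the periods of a Calabi--Yau variety of dimension $m-1$, whose
monodromy is a classical group in dimension at least $m$. The proof uses the Fourier
transform of $\cD$-modules to reduce the absence of cancellations between diagrams to
the nonvanishing of a product of four-gluon tree amplitudes.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Does perturbative quantum field theory produce only periods of mixed Tate motives?
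Aluffi and Marcolli \cite{AluMa} looked for a geometric reason that would give an
affirmative answer for all graphs at once. For individual graphs the motivic answer is
now known to be negative (\cite{BeBro}, \cite{BrSch}, \cite{BrDo}). The expectation has
survived, however, for one distinguished {\em sum} over graphs, the maximally helicity
violating (MHV) amplitude of planar $\cN=4$ super Yang--Mills theory. It is conjectured,
following \cite{ABCGPT}, that after subtraction of its infrared divergences this
amplitude is a multiple polylogarithm, for every number $n$ of particles and every
number $\ell$ of loops.

This conjecture underlies the theory of motivic amplitudes \cite{GGSVV} and the symbol
bootstrap. It is supported by many computations, among them those for eight particles
at three and four loops (\cite{LiZh}, \cite{CHJL}), and it remains the stated
expectation in recent work such as \cite{CSTVZ}. Elliptic and Calabi--Yau periods have
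been found in other helicity sectors, where a component of the amplitude is a single
Feynman integral (\cite{CHLa}, \cite{BMSHW}, \cite{BHMHW}). It is also known that a
logarithmic integrand, such as that of the MHV amplitude, does not by itself guarantee
a polylogarithmic integral \cite{BrDu}.

In this paper we show that the conjecture fails at five loops. We use the description
of the MHV amplitude as the expectation value $W_n$ of a Wilson loop along a polygon
with $n$ null sides (\cite{AlMal}, \cite{DKS}, \cite{BHT}), and our theorem is about
this Wilson loop. For every $m\ge 2$ we consider a family of Calabi--Yau varieties of
dimension $m-1$, depending on $2m+2$ points of spacetime, and the differential module
$V_m$ generated by its holomorphic form. We prove (Theorem~\ref{main}) that
\begin{quote}
{\em for $n\ge 4m+4$, the module $V_m$ attached to any $2m+2$ pairwise non-adjacent
vertices of the polygon is a composition factor of the differential module generated
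by the $(2m+1)$-loop term of $W_n$.}
\end{quote}
For $m=2$ the family is the elliptic curve of the double box, and it follows that the
five-loop term is not a polylogarithm for any $n\ge 12$. As $m$ grows, neither elliptic
polylogarithms nor iterated integrals over any fixed finite collection of geometries
suffice. These are statements about functions, and no transcendence conjecture is
involved.

We never evaluate a five-loop integral. In \S\ref{DiffSec} we explain how composition
factors can be detected along a single hypersurface. The module $V_m$ and the relevant
hypersurface are studied in \S\ref{CYSec}, and in \S\ref{FourierSec} we show that $V_m$
occurs in a scalar tree integral in position space. In \S\ref{WilsonSec} we find that
only tree diagrams of the Wilson loop can be singular along the hypersurface, and that
their contributions do not cancel. The main theorem is deduced in \S\ref{MainSec}.
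Regularization, and the passage to the finite remainder of the amplitude, are discussed
in \S\ref{Divs}.

Several ingredients come from earlier work. The varieties are the traintrack geometries
of \cite{BHMHW}, \cite{VeVo}, \cite{CHT}. The microlocal study of Landau singularities
goes back to Sato and to Kashiwara--Kawai \cite{KaKa}, and the link between Fourier
transform and projective duality to Brylinski \cite{Bry}. Landau singularities in
position space and their relation to scattering amplitudes are discussed in \cite{MSZ}.
In \cite{CHJL} a cut of a Wilson loop graph is used to explain new square roots in the
four-loop MHV amplitude.

\bigskip

We now fix notation. On $\C^4$ we use the quadratic form $z^2=\sum_\mu (z^\mu)^2$. Let
$\cP_n$ be the variety of polygons $(z_1,\dots,z_n)$, with indices modulo $n$, such that
$(z_i-z_j)^2$ vanishes for adjacent vertices and is nonzero for non-adjacent ones. The
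{\em Euclidean region} is the open set where the nonzero squared distances have
positive real part. It contains the polygon $z_j=(|1+\omega|\,\omega^j,\omega^{2j})$,
where $\omega=e^{2\pi i/n}$ and $\C\times\C=\R^2\times\R^2$ is embedded in $\C^4$ as
$\R^2\oplus i\R^2$. All functions on $\cP_n$ will be germs at a fixed point of this
region.

Consider a $U(N)$ gauge theory in Feynman gauge, with any massless adjoint matter
fields that occur at least quadratically in the Lagrangian. All couplings are tied to
the gauge coupling $g$, so that powers of $g^2$ count loops. Pure Yang--Mills theory and
$\cN=4$ super Yang--Mills theory are examples. With $\lambda=g^2N$, the planar Wilson
loop is
\[
W_n=\lim_{N\to\infty}\frac1N\Big\langle {\rm Tr}\,{\rm P}\exp\Big(ig\oint A\Big)\Big\rangle
=1+\sum_{\ell\ge1}\lambda^\ell\,W_n^{(\ell)} .
\]
Its expansion is built from the connected planar Green functions of the gauge field.
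The one with $r$ legs and $h$ loops comes with the factor $\lambda^{r-1+h}$. For $h=0$
it is the color-ordered tree Green function of pure Yang--Mills theory.

\begin{defn}\label{diagram}
A diagram consists of the following data.
\begin{itemize}
\item A finite set of legs, cyclically ordered along the polygon. Each leg is either
{\em free} and assigned to a side, or {\em pinned} at a vertex, where it carries a
Lorentz index.
\item A non-crossing partition of the legs into {\em blocks}.
\item A loop number $h\ge 0$ for each block, with $h\geq 1$ if the block has one leg.
\end{itemize}
Its order is $\sum (r-1+h)$, summed over the blocks, $r$ being the number of legs. Two
blocks are linked if they have free legs on a common side, and the connected
components for this relation are the {\em clusters}. A cluster {\em touches} a vertex
if it has a leg pinned there or a free leg on a side ending there.
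\end{defn}

The value of a diagram is the product of the Green functions of its blocks, integrated
over the ordered positions of the free legs. Then $W_n^{(\ell)}$ is the sum of the
values of the diagrams of order $\ell$ without pinned legs. Many of these integrals
diverge, and their regularized values are Laurent series in a parameter $\epsilon$, with
poles of finite order. We take as given the following standard properties of
dimensional regularization (see \S\ref{DimReg}), and we assume nothing else about it.
\begin{itemize}
\item[(R1)] The value of a diagram is the product of the values of its clusters. The
value of a cluster depends only on the vertices that it touches.
\item[(R2)] The Laurent coefficients of these values are holonomic functions on $\cP_n$.
\item[(R3)] The fundamental theorem of calculus holds. Namely, let the polygon move so
that the pinned legs stay fixed and each side carrying a free leg stays on its line.
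Then the derivative of the value is a sum over the endpoints $z$ of these sides. In
the term for $z$, the free leg of that side nearest to $z$ is pinned at $z$ and
contracted with the velocity of $z$. The sign is $+$ at a terminal endpoint and $-$ at
an initial one.
\item[(R4)] The value of a tree block whose legs are pinned at distinct, pairwise
non-adjacent vertices is the four-dimensional Green function, up to $O(\epsilon)$.
\end{itemize}

\section{Differential modules and composition factors}\label{DiffSec}

\subsection{The mixed Tate condition}

Let $S$ be a smooth irreducible complex variety with function field $K$. A meromorphic
germ $f$ on $S$ is {\em holonomic} if the $K$-span $M(f)$ of $f$ and all its derivatives
has finite dimension. Then $M(f)$ is a differential module over $K$, and it has
finitely many composition factors. A differential module is {\em ramified} along an
irreducible hypersurface $\Lambda\subset S$ if its monodromy around a general point of
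$\Lambda$ is nontrivial.

\begin{defn}\label{Tate}
A holonomic germ $f$ is of mixed Tate type if every composition factor of $M(f)$
becomes trivial over a finite extension of $K$.
\end{defn}

The periods of a family of mixed Tate motives over a finite cover of an open subset of
$S$ have this property, because of the weight filtration. So does any polynomial, with
algebraic functions as coefficients, in multiple polylogarithms of algebraic arguments.
Indeed, the differential of a polylogarithm is a combination of polylogarithms of lower
weight, with algebraic one-forms as coefficients.

\subsection{Negligible functions}

Fix an irreducible hypersurface $\Lambda\subset S$, with conormal variety $T^*_\Lambda$.
We let $U$ denote a sufficiently small affine open set meeting $\Lambda$, and $\cD$ the
ring of differential operators on $U$. Finitely many holonomic germs generate a
holonomic $\cD$-module. After shrinking $U$, its characteristic variety lies in the
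union of $T^*_\Lambda$ and the zero section. We call a holonomic germ $f$
{\em negligible} if $T^*_\Lambda$ is not in the characteristic variety of $\cD f$.
Equivalently, $\cD f$ is $\cO$-coherent for $U$ small.

\begin{lem}\label{negl}
The negligible germs form a ring, stable under $\cD$. Let $\theta$ be a vector field on
$U$ that is not tangent to $\Lambda$. If $f$ is holonomic and $\theta f$ is negligible,
then $f$ is negligible.
\end{lem}

\proof The module $\cD(fg)$ lies in the image of $\cD f\otimes_\cO\cD g$, which is
$\cO$-coherent if both factors are. Sums and derivatives are clear. For the last
statement, $\cD f/\cD\theta f$ is a quotient of $\cD/\cD\theta$, and the symbol of
$\theta$ does not vanish on $T^*_\Lambda$.
\endproof

Let $\xi$ be a general point of $T^*_\Lambda$, and $\cE_\xi$ the ring of
microdifferential operators at $\xi$. We use three facts (\cite{Kas}, Chapter~7). The
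functor $\cE_\xi\otimes_\cD-$ is exact. It kills a coherent module precisely when $\xi$
is not in its characteristic variety. An element of $\cE_\xi$ is invertible if its
principal symbol is nonzero at $\xi$. In particular, negligible germs become zero after
tensoring with $\cE_\xi$.

\begin{lem}\label{micro}
Let $f,g$ belong to a holonomic $\cD$-module $\cN$ of germs. Suppose that $f=Pg$ in
$\cE_\xi\otimes\cN$, with $P\in\cE_\xi$ invertible. Then every composition factor of
$M(g)$ that is ramified along $\Lambda$ is a composition factor of $M(f)$.
\end{lem}

\proof We have $\cE_\xi f=\cE_\xi g$, so by exactness $\cE_\xi$ kills
$(\cD f+\cD g)/\cD f$. This module is therefore a vector bundle with connection near a
general point of $\Lambda$. Hence $(M(f)+M(g))/M(f)$ has no composition factor ramified
along $\Lambda$.
\endproof

\section{Traintrack graphs and Calabi--Yau varieties}\label{CYSec}

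From now on $m\ge2$, $k=2m+2$, and $X=(\C^4)^k$, with coordinates $x=(x_1,\dots,x_k)$.
Let $\Gamma$ be the tree formed by a path
\[
x_1=y_0,\ y_1,\ \dots,\ y_m,\ y_{m+1}=x_k
\]
together with two edges joining $y_j$ to $x_{2j}$ and $x_{2j+1}$, for $1\le j\le m$. It
has $m$ internal vertices, all of valence four, and $3m+1$ edges. It is the planar dual
of the $m$-loop traintrack graph. The edge vectors $\zeta_e$ are the differences
$y_j-y_{j+1}$ along the path, and $x_a-y_j$ for $a=2j,2j+1$.

\subsection{The varieties and their periods}

Let $Q\subset\P^5$ be the quadric compactifying $\C^4$. The light cone of a point is
the section of $Q$ by the tangent hyperplane at that point. Let
$\cY\subset X\times Q^m$ be defined by the $3m+1$ conditions that adjacent vertices of
$\Gamma$ are null separated, and let $Y_x$ be its fiber over $x$. We set
\[
\Omega={\rm Res}\ \frac{d^4y_1\cdots d^4y_m}{\prod_e \zeta_e^2} .
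\]
Fix a projective resolution $\tilde\cY\to\cY$ that is an isomorphism over the smooth
locus.

\begin{lem}\label{CY}
For general $x$, the fiber $\tilde Y_x$ is a smooth connected projective variety of
dimension $m-1$, and $\Omega$ spans $H^{m-1,0}(\tilde Y_x)$.
\end{lem}

\proof Root the tree at $x_1$. Each other vertex ranges over the light cone of its
parent, which is a cone over $\P^1\times\P^1$. Thus $\cY$ is open in an iterated bundle
of such cones. It is an irreducible complete intersection with rational singularities,
and it is smooth where no two adjacent vertices coincide. It maps onto $X$, since the
$y_j$ can be chosen one at a time, each on at most four hyperplane sections of $Q$. A
general fiber is therefore a complete intersection of dimension $m-1$ with rational
singularities. Each $y_j$ occurs in four equations and $K_Q=\cO(-4)$, so by adjunction
$\Omega$ generates the dualizing sheaf of $Y_x$.

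It remains to show that $h^0(\cO_{Y_x})=1$. In the Koszul resolution, a set $E$ of
edges contributes through $H^{|E|}(Q^m,\cO(-d_1,\dots,-d_m))$, where $d_j$ is the number
of edges of $E$ at $y_j$. The bundles $\cO_Q(-d)$ with $d=1,2,3$ have no cohomology. As
$\Gamma$ is connected, only the empty set and the set of all edges can contribute. For
the latter the cohomology lies in degree $4m\ne 3m+1$.
\endproof

\begin{defn}
We denote by $V_m$ the submodule generated by $\Omega$ in the Gauss--Manin module
$H^{m-1}(\tilde Y_x)$ over $\C(X)$.
\end{defn}

\begin{lem}\label{simple}
The module $V_m$ is simple, and it remains simple over every finite extension of
$\C(X)$.
\end{lem}

\proof By \cite{Del}, Proposition~1.13, a polarizable complex variation of Hodge
structure on a smooth quasi-projective variety is a direct sum
$\bigoplus S_i\otimes H_i$. Here the $S_i$ are variations with irreducible monodromy and
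the $H_i$ are constant. In our case the top Hodge bundle has rank one, so it lies in
$S_i\otimes h$ for a single $i$ and a single vector $h\in H_i$. Hence $V_m$ is the
differential module of $S_i$. The same argument applies after a finite base change.
\endproof

In particular, $V_m\cong M(\varpi)$ for every nonzero period $\varpi$ of $\Omega$.

\subsection{The on-shell variety and its dual}

Let $p=(p_1,\dots,p_k)$ be the coordinates on the dual space $X^\vee$. On the subspace
$\sum p_a=0$ we set $u_0=0$ and $u_i=p_1+\cdots+p_i$ for $0<i<k$. Each edge of $\Gamma$
carries a momentum $p_e$. It is $p_a$ for the edge $x_a-y_j$, and it is
$q_j=u_{2j+1}$ for the edge $y_j-y_{j+1}$. Conservation of momentum at the $y_j$ gives
\begin{equation}\label{conserv}
\sum_e p_e\cdot d\zeta_e=\sum_a p_a\cdot dx_a .
\end{equation}

For $b,c\in\C^4$ with $(b-c)^2\ne0$, let $S(b,c)$ be the intersection of their light
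cones. It is a smooth affine quadric surface. It is not contained in the light cone of
a third point, because it spans the $\P^3$ orthogonal to the line $bc$, and this line
meets $Q$ only in $b$ and $c$.

The equations $p_e^2=0$ say that the points $u_1,u_3,\dots,u_{2m+1}$ lie on the light
cone of $0$, and that $u_{2j}\in S(u_{2j-1},u_{2j+1})$ for $1\leq j\leq m$. Choosing
first the odd points and then the even points generally gives an irreducible variety.
We call its closure $Z\subset X^\vee$ the {\em on-shell variety}.

\begin{lem}\label{onshell}
At a general point of $Z$ the following hold.
\begin{enumerate}
\item All $p_e$ are nonzero, and the equations $\sum p_a=0$, $p_e^2=0$ are transversal.
\item For $i\neq j$, the square $(u_i-u_j)^2$ is nonzero unless it is one of the $p_e^2$.
\item The four momenta at $y_j$ span a hyperplane $n_j^\perp$ with $n_j^2\ne0$.
\end{enumerate}
\end{lem}

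\proof Statements (1) and (2) follow from the successive choices just described and
the property of $S(b,c)$. For (3), the Gram determinant of three of the four momenta is
a nonzero multiple of $st(s+t)$, where $s=u_{2j}^2$ and $t=(u_{2j+1}-u_{2j-1})^2\ne0$. As
a function of $u_{2j}\in S(u_{2j-1},u_{2j+1})$, the invariant $s$ is not constant, since
it vanishes at $u_{2j}=0$ but not identically.
\endproof

Given a general $p\in Z$ and numbers $\alpha_e\in\C^*$, the equations
\begin{equation}\label{landau}
\alpha_e\zeta_e=p_e
\end{equation}
determine a smooth point $(x,y)$ of $\cY$, up to translation. Let $L\subset X$ be the
closure of the set of points $x$ obtained in this way. It is irreducible.

\begin{lem}\label{node}
The variety $L$ is a hypersurface. For general $p$ and $\alpha$, its conormal direction
at the point \eqref{landau} is $\sum p_a\cdot dx_a$. Near $(x,y)$ the family $\cY$ has the
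form
\[
c_1^2+\cdots+c_m^2=\Delta(x),
\]
where $\Delta$ is a reduced local equation of $L$.
\end{lem}

\proof A tangent vector $\delta y$ to $Y_x$ satisfies $p_e\cdot\delta\zeta_e=0$ for all
$e$. Suppose that $\delta y_{j-1}$ is orthogonal to $q_{j-1}$, as is the case for $j=1$.
Then $\delta y_j$ is orthogonal to $q_{j-1}$, $p_{2j}$ and $p_{2j+1}$. Thus
$\delta y_j=c_jn_j$, and this vector is orthogonal to $q_j$. Conversely, any choice of
the $c_j$ solves the equations. So the tangent space has dimension $m$, and there is
exactly one relation among the $y$-differentials of the $3m+1$ equations. By
\eqref{conserv} it is given by the function $\phi=\sum\alpha_e\zeta_e^2$, whose total
differential at our point is $2\sum p_a\cdot dx_a\neq 0$.

It follows that $3m$ of the equations define a smooth family of $m$-folds, inside which
$\cY$ is given by $\phi=0$. On the fiber over $x$, the function $\phi$ has a critical
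point with Hessian
\[
\sum_{j=1}^m(\alpha_{2j}+\alpha_{2j+1})\,n_j^2\,c_j^2
+\sum_{e\ \text{in the path}}\alpha_e(\delta\zeta_e)^2 ,
\]
where $\alpha_a$ refers to the edge ending at $x_a$. This form is nondegenerate when the
sums $\alpha_{2j}+\alpha_{2j+1}$ are large, hence for general $\alpha$. The Morse lemma
with parameters gives the normal form, with $d\Delta$ a nonzero multiple of
$\sum p_a\cdot dx_a$. At a nearby singular point of a fiber, the coefficients of the
relation among the differentials give a nearby solution of \eqref{landau}. Therefore
$\Delta=0$ is a local equation of $L$.
\endproof

\subsection{Monodromy}

We need a second degeneration, in which the fiber is locally a product of nodal curves.

\begin{lem}\label{torus}
There is a smooth point of $\cY$ near which the family has the form
\[
b_jc_j=(x_{2j}-x_{2j+1})^2,\qquad 1\le j\le m-1,
\]
for suitable functions $b_j,c_j$ vanishing at the point, and at which
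$x_{2j}\neq x_{2j+1}$.
\end{lem}

\proof Start from a general null path $y_0,\dots,y_{m+1}$. For $1\leq j<m$ choose a null
vector $\eta_j$ with $\eta_j\cdot(y_j-y_{j-1})\ne0$, and set $x_{2j}=y_j+\eta_j$,
$x_{2j+1}=y_j-\eta_j$. Choose $x_{2m},x_{2m+1}$ on the light cone of $y_m$ so that the
four edge vectors at $y_m$ are independent. Then the four equations involving $y_m$
determine it locally as a function of $y_{m-1}$ and $x$.

For $j<m$, regard $y_{j-1}$ and $x$ as parameters. The equations
$(y-y_{j-1})^2=(y-x_{2j})^2=0$ define a smooth surface near $y_j$, whose tangent plane
is nondegenerate. At the chosen parameters,
\[
(y-x_{2j})^2+(y-x_{2j+1})^2=2(y-y_j)^2,
\]
so $(y-x_{2j+1})^2$ has a nondegenerate critical point on this surface. The critical
value has nonzero derivative with respect to $x_{2j+1}$. It vanishes whenever
$x_{2j}-x_{2j+1}$ is null, since the critical point is then the point of the line
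$x_{2j}x_{2j+1}$ that is null separated from $y_{j-1}$. Hence the critical value is a
unit times $(x_{2j}-x_{2j+1})^2$. We apply the Morse lemma for $j=1,\dots,m-1$ in turn,
absorbing the units in the $b_j$.
\endproof

\begin{prop}\label{mono}
The module $V_m$ is ramified along $L$. Its monodromy group contains a unipotent
element with a Jordan block of size $m$. In particular, $V_m$ has rank at least $m$ and
infinite monodromy.
\end{prop}

\proof Put $d=m-1$. In both local models $\Omega$ generates the relative dualizing
sheaf. In Lemma~\ref{torus} it is therefore a unit times $\bigwedge db_j/b_j$, and its
period over the vanishing $d$-torus has a nonzero limit. In Lemma~\ref{node} its period
over the vanishing $d$-sphere is a unit times $\Delta^{m/2-1}$. For odd $m$ this already
shows that $V_m$ is ramified along $L$.

Restrict $\tilde\cY$ to a general line through the relevant point of $X$, and let $F$ be
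the Milnor fiber at the chosen point of $\cY$. The restriction from the limit of
$H^d(\tilde Y_x)$ to $H^d(F)$ is a morphism of mixed Hodge structures \cite{Sai}. It is
nonzero on the local system of $V_m$, because the periods above are nonzero. This local
system is a direct summand. The weight filtration on it is thus the monodromy
filtration, centered at $d$, of the logarithm $\mathsf N$ of the unipotent part of the
monodromy.

For the torus, $H^d(F)=\Q(-d)$ has weight $2d$, so $\mathsf N^d\ne0$ on $V_m$. For the
sphere with $m$ even, $H^d(F)=\Q(-m/2)$ has weight $d+1$, so $\mathsf N\ne0$ on $V_m$.
\endproof

\section{Tree integrals and the Fourier transform}\label{FourierSec}

A variety defined by the poles of an integrand need not be visible in the integral,
since the domain of integration may fail to detect its cohomology. In this section we
prove that the Euclidean integral of $\Gamma$ does detect $V_m$.

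\subsection{Tree integrals}

Let $t$ be a planar tree with leaves $x_1,\dots,x_k$ in cyclic order, and internal
vertices of valence at least three. For real $x$, set
\[
I_t(x)=\int\prod_{y}d^4y\ \prod_{e\in t}\frac1{4\pi^2\zeta_e^2},
\]
where each internal vertex $y$ ranges over $\R^4$. We write $I=I_\Gamma$. Let
$\cU\subset X$ be the open set where ${\rm Re}\,(x_a-x_b)^2>0$ for all $a\ne b$. It is
connected, since scaling imaginary parts to zero retracts it onto the space of real
configurations of distinct points.

\begin{lem}\label{trees}
The integral $I_t$ is a tempered distribution on $\R^{4k}$, with Fourier transform
$(2\pi)^4\delta(\sum p_a)\prod_{e\in t}p_e^{-2}$. Away from the diagonals it is the
restriction of a holomorphic function on $\cU$.
\end{lem}

\proof The momenta $p_e$ are the differences $u_i-u_j$ along the edges of a dissected
polygon. In such a graph, $r+1\geq 2$ vertices span at most $2r-1$ edges. Since
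$2(2r-1)<4r$, power counting shows that the homogeneous function $\prod p_e^{-2}$ is
locally integrable, hence tempered. Write
$p_e^{-2}=\int_0^\infty e^{-\tau_ep_e^2}d\tau_e$ and transform the Gaussians. This gives
\[
I_t(x)=\int c(\tau)\exp\Big(-\sum_{a<b}c_{ab}(\tau)(x_a-x_b)^2\Big)d\tau ,
\]
with $c>0$. Here $c_{ab}\ge0$, because a Schur complement of a weighted graph Laplacian
is again such a Laplacian. Pairing with Gaussian test functions and using positivity
justifies these steps, and shows that the integral is finite for almost all real $x$.
As a function of independent positive variables $(x_a-x_b)^2$, it is homogeneous and
nonincreasing in each variable. It therefore converges locally uniformly on $\cU$.
\endproof

\subsection{The Fourier transform of the period module}

Let $\cA$ be the Weyl algebra of $X$. The Fourier transform $\hat\cM$ of an $\cA$-module
$\cM$ is the same space, viewed as a module over the Weyl algebra of $X^\vee$, with $p_a$
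acting as $-i\,\partial/\partial x_a$.

Suppose that $\cM=\cA f$, where $f$ is an eigenvector of the Euler field. Then $\cM$ and
$\hat\cM$ have the same characteristic cycle in $X\times X^\vee$ (cf.\ \cite{Bry}).
Indeed, filter $\cM$ by the degree of operators in the derivatives, or by their degree
in the coordinates. On each eigenspace of the Euler field the two filtrations differ by
a shift, so the associated graded modules agree.

We denote by $\delta_Z$ the simple module on $X^\vee$ that coincides with the module of
delta functions along $Z$ near a general point of $Z$. The holonomic module
$\cA\Omega\subset V_m$ has a simple submodule $\cV$. It is torsion free over $\C[X]$, and
its generic fiber is $V_m$ by Lemma~\ref{simple}.

\begin{prop}\label{fourier}
We have $\hat\cV\cong\delta_Z$. The conormal variety $T^*_L$ has multiplicity one in the
characteristic cycle of $\cV$.
\end{prop}

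\proof Use $x_1$ and the $\zeta_e$ as coordinates on $X\times(\C^4)^m$. Let $\cN$ be the
quotient of the Weyl algebra of this space by the left ideal generated by the overall
translations, the Laplacians in the $\zeta_e$, and the infinitesimal rotations of each
$\zeta_e$. These operators kill the rational function $\prod\zeta_e^{-2}$. Set
$\cM=\cN/\sum_j\partial_{y_j}\cN$.

Let $\gamma$ be the vanishing torus of Lemma~\ref{torus}. Integration over the Leray tube
around $\gamma$ is $\cA$-linear and kills $y$-derivatives. It thus maps $\cM$ to a module
of germs, and sends the class of $1$ to a nonzero multiple of $\int_\gamma\Omega$. Hence
$\cA\Omega$, and with it $\cV$, is a subquotient of $\cM$.

The coordinates dual to $x_1$ and $\zeta_e$ are the total momentum $\rho$ and the $p_e$.
In them, $\hat\cN$ is defined by $\rho$, the $p_e^2$, and the rotations of each $p_e$.
Where $p_e\ne0$, the rotations span the tangent spaces to the level sets of $p_e^2$. So
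where all $p_e\ne0$, the module $\hat\cN$ is the module of delta functions along the
smooth variety $\{\rho=0,\ p_e^2=0\}$. The module $\hat\cM$ is the restriction of
$\hat\cN$ to the linear subspace $X^\vee$ on which the momenta of the $y_j$ vanish. By
Lemma~\ref{onshell}(1) this restriction is transversal at a general point of $Z$, and
there $\hat\cM$ coincides with $\delta_Z$.

The form $\Omega$ is homogeneous, so $\cV$ is generated by an eigenvector of the Euler
field. By Proposition~\ref{mono} its characteristic variety contains $T^*_L$, and by
Lemma~\ref{node} the projection of $T^*_L$ to $X^\vee$ is dense in $Z$. Thus $\hat\cV$ is
nonzero at a general point of $Z$. Being a simple subquotient of $\hat\cM$, it is
$\delta_Z$. The characteristic cycle of $\delta_Z$ has a single component dominating $Z$,
with multiplicity one, and this component must be $T^*_L$.
\endproof

\begin{thm}\label{detect}
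The module $V_m$ is a composition factor of $M(I)$.
\end{thm}

\proof Let $\cM$ be the $\cA$-module generated by the {\em distribution} $I$. Restricting
Fourier transforms to the open set $\prod p_e^2\ne0$ maps $\hat\cM$ onto the algebraic
module generated by $\delta(\sum p_a)\prod p_e^{-2}$. Near a general point of $Z$, the
$p_e^2$ define a normal crossings divisor in the subspace $\sum p_a=0$, with deepest
stratum $Z$. There the algebraic module maps onto $\delta_Z$. So $\delta_Z$ is a
subquotient of $\hat\cM$, and $\cV$ is a subquotient of $\cM$.

Now map $\cM$ onto the $\cA$-module generated by the germ of $I$ at a point of $\cU$.
Since $\cU$ is connected, an element of the kernel is a tempered distribution supported
on the diagonals. It is killed by a power of $\prod_{a<b}(x_a-x_b)^2$. The kernel is thus
a torsion module, and $\cV$ is not a subquotient of it. Hence $\cV$ is a subquotient of
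the module of germs. Tensoring with $\C(X)$ gives the result.
\endproof

Proposition~\ref{fourier} also shows that the monodromy of $V_m$ is large.

\begin{cor}\label{big}
The derived Lie algebra of the differential Galois group of $V_m$ is
$\mathfrak{sl}_r$, $\mathfrak{so}_r$ or $\mathfrak{sp}_r$, where $r\ge m$ is the rank of
$V_m$.
\end{cor}

\proof By Lemma~\ref{simple} this Lie algebra is semisimple and acts irreducibly. The
module $\cV$ is the minimal extension of a connection with regular singularities. Its
multiplicity along $T^*_L$ is therefore the rank of $T-1$, where $T$ is the local
monodromy. So $T$ is a pseudo-reflection. An irreducible semisimple Lie subalgebra of
$\mathfrak{gl}_r$ normalized by a pseudo-reflection is one of the three listed
(\cite{Katz}, Theorem~1.4).
\endproof

\section{Wilson loop diagrams and tree amplitudes}\label{WilsonSec}

\subsection{Marked polygons}\label{marked}

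Let $n\ge2k$. Mark $k$ pairwise non-adjacent vertices of the polygon, and call them
$x_1,\dots,x_k$ in cyclic order. This defines a map $\pi:\cP_n\to X$. Let $e_a^+$ be the
side leaving $x_a$ and $e_a^-$ the side arriving at $x_a$. These $2k$ sides are distinct.
We write $v_a^\pm$ for their direction vectors, normalized to have first coordinate $1$.

We recall the momentum twistor coordinates \cite{Hod}. Points of $Q$ are lines in
$\P^3$, and two points are null separated when the lines meet. Writing $z_i$ as the line
$Z_{i-1}Z_i$ identifies $\cP_n$ with an open subset of $(\P^3)^n$. The marked vertices
involve disjoint pairs of the $Z_i$. Hence $\cP_n$ is open in
\begin{equation}\label{product}
X\times(\P^1)^{2k}\times(\P^3)^{n-2k},
\end{equation}
and $\pi$ is the first projection. Its image is the set where all $(x_a-x_b)^2\ne0$. In
particular, $\pi^*V_m$ is simple and has the same differential Galois group as $V_m$.

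On a fiber of $\pi$, the $k$ arcs between marked vertices vary independently. If $x_a$
and $x_{a+1}$ have a common neighbor $w_a$, it ranges over a dense subset of
$S(x_a,x_{a+1})$. If the arc is longer, the pair $(v_a^+,v_{a+1}^-)$ ranges over a dense
set of pairs of null directions. Both statements follow from the fact that the side
$[z_i,z_{i+1}]$ corresponds to the point $Z_i$ and the plane $Z_{i-1}Z_iZ_{i+1}$. In
either case each single direction $v_a^\pm$ is general.

From now on, ``negligible'' refers to $\Lambda=\pi^{-1}(L)$. A Laurent series in
$\epsilon$ is negligible if all its coefficients are.

\begin{lem}\label{missing}
The locus $\Lambda$ is an irreducible hypersurface in $\cP_n$. At a general point its
conormal direction is $\sum p_a\cdot dx_a$, with $p$ general in $Z$ and
$v_a^\pm\cdot p_a\ne0$. A diagram is negligible unless one of its clusters touches all
the marked vertices.
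\end{lem}

\proof All the $p_a$ are nonzero, so $L$ is not one of the hypersurfaces
$(x_a-x_b)^2=0$. The first two claims now follow from Lemma~\ref{node} and the
description of the fibers. The vertex $x_a$ can be moved, with all other vertices fixed,
in any direction orthogonal to $v_a^+$ and $v_a^-$. The only null vectors in the span of
$v_a^+$ and $v_a^-$ are their multiples, so $p_a$ is not in that span. Some such motion is
therefore not tangent to $\Lambda$. By (R1) it kills the value of every cluster that does
not touch $x_a$. We conclude by (R2) and Lemma~\ref{negl}.
\endproof

\subsection{Reduction to trees}

For $s\in\{\pm\}^k$, let $T_s$ be the value of the diagram with a single tree block and
one free leg on each side $e_a^{s_a}$. Let $G$ be the color-ordered tree Green function
with $k$ legs. We view it as a multilinear form in $k$ vectors, depending on $x\in\cU$.

We define vector fields $\theta_a^\pm$ on $\cP_n$. Write $x_a=z_i$. Under $\theta_a^+$, the
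vertex $z_i$ moves with velocity $v_a^+$, the vertex $z_{i-1}$ slides along the line
$z_{i-2}z_{i-1}$ so as to stay null separated from $z_i$, and the others are fixed. This
is possible because $(z_i-z_{i-2})^2\ne0$. The only side that leaves its line is $e_a^-$.
The field $\theta_a^-$ is defined symmetrically: it moves $x_a$ with velocity $v_a^-$,
and only $e_a^+$ leaves its line. The only marked vertex moved by $\theta_a^\pm$ is $x_a$.
Its symbol on $T^*_\Lambda$ is thus $v_a^\pm\cdot p_a\ne0$.

\begin{prop}\label{reduce}
Modulo negligible series, we have $W_n^{(\ell)}\equiv0$ for $\ell<k-1$, and
\begin{equation}\label{sumT}
W_n^{(k-1)}\equiv\sum_sT_s .
\end{equation}
The coefficient $T_s^0$ of $\epsilon^0$ in $T_s$ satisfies
\begin{equation}\label{slide}
\theta_k^{s_k}\cdots\theta_1^{s_1}\,T_s^0\equiv
\Big(\prod_a(-s_a)\Big)\,G(v_1^{s_1},\dots,v_k^{s_k}).
\end{equation}
\end{prop}

\proof Consider a cluster without pinned legs that touches all the marked vertices. It
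has legs on at least $k$ sides. Form the bipartite graph whose vertices are its blocks
and these sides, and whose edges are its legs. This graph is connected, so
\[
\sum_{\rm blocks}(r-1)\ \ge\ \#\{\text{sides}\}-1\ \ge\ k-1 .
\]
With Lemma~\ref{missing} this proves the first claim. In order $k-1$, a diagram that is
not negligible must consist of one such cluster, with equality throughout. All its
blocks then have $h=0$, hence at least two legs. Its sides are the $e_a^{s_a}$ for some
$s$, and its bipartite graph is a tree.

Apply $\theta_a^{s_a}$ to such a diagram. By (R3) we obtain terms in which one leg is
pinned. In one term it is pinned at $x_a$. In any other term it is pinned at the
unmarked endpoint of a side $e_b^{s_b}$. Two kinds of terms are negligible by
Lemma~\ref{missing}.
\begin{itemize}
\item Suppose the side carried at least two legs. Pinning one of them deletes an edge of
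the bipartite tree and leaves two clusters. Every block has at least two legs, so each
cluster has a leg on a side, different from the given one, that the other cluster does
not use. Neither cluster touches all the marked vertices.
\item Suppose $e_b^{s_b}$ carried one leg, which is now pinned at the unmarked endpoint.
Then the diagram no longer touches $x_b$.
\end{itemize}

If there is more than one block, some side $e_a^{s_a}$ carries at least two legs. All
terms produced by $\theta_a^{s_a}$ are then negligible, and so is the diagram, by
Lemma~\ref{negl}. This proves \eqref{sumT}. For $T_s$, apply the $k$ vector fields in turn.
They preserve the normalized directions $v_b^{s_b}$ and fix the legs already pinned at
marked vertices. At each step the only term that survives has the next leg pinned at
$x_a$ and contracted with $-s_av_a^{s_a}$. Now (R4) gives \eqref{slide}.
\endproof

\subsection{The residue of the tree amplitude}

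The Green function $G$ is a sum of derivatives of the integrals $I_t$. By
Lemma~\ref{trees}, its Fourier transform is $(2\pi)^4\delta(\sum p_a)\,A(p)\prod_ap_a^{-2}$.
Here $A(p)$ is, up to a nonzero constant, the sum of the amputated color-ordered tree
graphs. It is homogeneous of degree $4-k$, with at most simple poles along the quadrics
$(u_i-u_j)^2=0$. Let $B(p)$ be the product of those $(u_i-u_j)^2$ that are not among the
$p_e^2$, $e\in\Gamma$. Then
\[
C(p)=B(p)\,q_1^2\cdots q_{m-1}^2\,A(p)
\]
is a tensor whose components are homogeneous polynomials of the same degree as $B$.
Viewing $B$ and $C$ as differential operators with constant coefficients, we have on
$\cU$
\begin{equation}\label{BGCI}
B\,G=C\,I .
\end{equation}

By Lemma~\ref{onshell}(2), $B$ is nonzero at a general point $p\in Z$. We fix such a point
and consider the multilinear form $\Phi=C(p)/B(p)$. Only the graphs containing all the
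propagators $q_1,\dots,q_{m-1}$ contribute to it. Hence $\Phi$ is, up to a nonzero
constant, the contraction along $\Gamma$ of $m$ four-gluon amplitudes $A_4$, one at each
vertex $y_j$.

We recall the properties of $A_4$ (see \cite{Dix}). A {\em polarization} for a null
momentum $q$ is a vector orthogonal to $q$. The totally null planes of $\C^4$ form two
families, labeled $\pm$, and two such planes that meet in a line belong to opposite
families. A null polarization that is not a multiple of $q$ spans a totally null plane
with $q$. The label of this plane is its {\em helicity}. Vectors of the two helicities
form a hyperbolic basis of $q^\perp/q$.

Evaluated on four polarizations, $A_4$ vanishes if one of them is a multiple of its
momentum. This is the Ward identity. On vectors of definite helicity, and for momenta
as in Lemma~\ref{onshell}(3), it is nonzero precisely when each helicity occurs twice.
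It is then given by the Parke--Taylor formula.

Thus three polarizations at a vertex produce a polarization, the {\em current}, on the
fourth edge. If their helicities are $+,+,-$ in any order, the current has helicity $+$.
If their helicities are all equal, or if one of them is a multiple of its momentum, the
current is a multiple of its momentum.

\begin{prop}\label{nonzero}
For a general polygon over a general point of $L$, with conormal direction $p$, set
\[
J_a=\frac{v_a^-}{v_a^-\cdot p_a}-\frac{v_a^+}{v_a^+\cdot p_a} .
\]
Then $\Phi(J_1,\dots,J_k)\ne0$.
\end{prop}

\proof We fix $x\in L$, and show that this rational function of the directions does not
vanish identically on the fiber. By \S\ref{marked}, an arc with more than two sides
imposes no relation between its two end directions. It is therefore enough to treat the
case where every arc has a single intermediate vertex $w_a\in S(x_a,x_{a+1})$. Then
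$J_a=j_a^-(w_{a-1})-j_a^+(w_a)$, with indices modulo $k$, where
\[
j_a^+(w)=\frac{w-x_a}{(w-x_a)\cdot p_a},\qquad
j_{a+1}^-(w)=\frac{w-x_{a+1}}{(w-x_{a+1})\cdot p_{a+1}} .
\]

Move each $w_a$ along one of the two lines $w_a+\tau_a\eta_a$ of the quadric surface. The
planes $\langle\eta_a,w_a-x_a\rangle$ and $\langle\eta_a,w_a-x_{a+1}\rangle$ are totally
null and meet in a line, so they belong to opposite families. The family of the first
can be prescribed by the choice of the line. The derivative
$\eps_a=\partial j_a^+/\partial\tau_a$ is a nonzero vector of the first plane, orthogonal
to $p_a$. That plane does not contain $p_a$, since $(w_a-x_a)\cdot p_a\neq 0$. So $\eps_a$
is a polarization whose helicity is opposite to the label of the plane. The same holds
for $\eps'_{a+1}=\partial j_{a+1}^-/\partial\tau_a$ and the second plane. Hence the
helicities $h_a$ of the $\eps_a$ can be chosen freely, and $\eps'_{a+1}$ has helicity
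$-h_a$.

Differentiate once with respect to each $\tau_a$. The mixed second derivatives of $J_a$
vanish, so each argument of $\Phi$ must receive exactly one derivative. Either $\tau_a$
acts on $J_a$ for all $a$, or it acts on $J_{a+1}$ for all $a$. Since $k$ is even,
\begin{equation}\label{twoterms}
\frac{\partial^k\,\Phi(J_1,\dots,J_k)}{\partial\tau_1\cdots\partial\tau_k}
=\Phi(\eps_1,\dots,\eps_k)+\Phi(\eps'_1,\dots,\eps'_k).
\end{equation}
We choose
\[
h_1=h_k=+,\qquad (h_{2j},h_{2j+1})=(+,-)\ \text{ for }1\le j<m,\qquad
h_{2m}=h_{2m+1}=- .
\]
In the first term of \eqref{twoterms}, the current leaving each of $y_1,\dots,y_{m-1}$ has
helicity $+$. The helicities at $y_m$ are then $+,-,-,+$, and this term is nonzero. In
the second term, the three external helicities at $y_1$ are $-h_k,-h_1,-h_2$. They are
all negative, since $m\ge2$. Every current is then a multiple of its momentum, and the
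term vanishes. So \eqref{twoterms} is nonzero.
\endproof

\section{Wilson loops and mixed Tate motives}\label{MainSec}

\subsection{The main theorem}

We can now combine the results of the last two sections.

\begin{thm}\label{main}
Let $m\ge2$ and $n\ge4m+4$, and mark any $2m+2$ pairwise non-adjacent vertices. Let $F$
be the coefficient of $\epsilon^0$ in $W_n^{(2m+1)}$, or any germ that differs from it by
a negligible one. Then $\pi^*V_m$ is a composition factor of $M(F)$. In particular, $F$
is not of mixed Tate type.
\end{thm}

\proof Let $\cN$ be the $\cD$-module on $\cP_n$ generated by $F$, the $T_s^0$, and the
pullbacks of $I$ and of the components $G_\mu$ of $G$, where $\mu=(\mu_1,\dots,\mu_k)$. We
lift the operators $B$ and $C_\mu$ to $\cP_n$ by means of \eqref{product}. Let $\xi$ be a
general point of $T^*_\Lambda$. The operators $B$ and $\theta_a^\pm$ are invertible in
$\cE_\xi$. By \eqref{sumT}, \eqref{slide} and \eqref{BGCI}, we have $F=P\,\pi^*I$ in
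$\cE_\xi\otimes\cN$, where
\[
P=\sum_{s}\ (\theta_k^{s_k}\cdots\theta_1^{s_1})^{-1}
\sum_\mu\Big(\prod_a(-s_a)(v_a^{s_a})^{\mu_a}\Big)B^{-1}C_\mu .
\]
Each term has order at most $-k$. By multilinearity, the symbol of order $-k$ is
\[
\sum_s\Phi\Big(\frac{-s_1v_1^{s_1}}{v_1^{s_1}\cdot p_1},\dots,
\frac{-s_kv_k^{s_k}}{v_k^{s_k}\cdot p_k}\Big)=\Phi(J_1,\dots,J_k).
\]
It is nonzero by Proposition~\ref{nonzero}, so $P$ is invertible.

By Theorem~\ref{detect}, $\pi^*V_m$ is a composition factor of $M(\pi^*I)$. By
Proposition~\ref{mono} it is ramified along $\Lambda$. Lemma~\ref{micro} shows that it is a
composition factor of $M(F)$. Its monodromy is infinite, so it does not become trivial
over a finite extension.
\endproof

\subsection{The case of five loops}

\begin{cor}\label{five}
For every $n\ge12$, the finite part of $W_n^{(5)}$ is not a polynomial, with algebraic
coefficients, in multiple polylogarithms of algebraic functions of the polygon. Its
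differential module has the $H^1$ of a non-isotrivial curve of genus one as a
composition factor.
\end{cor}

\proof Take $m=2$. Then $Y_x$ is a curve of genus one by Lemma~\ref{CY}. By
Proposition~\ref{mono}, $V_2$ is all of $H^1(Y_x)$ and has infinite monodromy.
\endproof

\begin{ex}{\rm
Let $n=12$ and $x_a=z_{2a}$. In $\P^3$, let $Q_1$ be the quadric containing the lines
$Z_1Z_2$, $Z_3Z_4$, $Z_5Z_6$, and let $Q_2$ be the quadric containing $Z_7Z_8$, $Z_9Z_{10}$,
$Z_{11}Z_{12}$. The points $y_1,y_2$ are lines of the opposite rulings of $Q_1$ and $Q_2$,
and they are required to meet. Hence $Y_x=Q_1\cap Q_2$, as in \cite{VeVo}. The five-loop
dodecagon therefore involves the periods of the curve
\[
w^2=\det(Q_1+\tau Q_2).
\]
}\end{ex}

The graph $\Gamma$ with $m=1$ corresponds to three loops and eight sides. Its variety
$Y_x$ consists of two points, exchanged by the square root of the four-mass box. This is
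exactly the order at which that square root was found to enter the MHV amplitude
\cite{LiZh}. The elliptic curve at five loops is the next member of the same sequence.
Our argument gives no information for $n\le11$ or $\ell\le4$, and it does not conflict
with the conjectures on six- and seven-particle amplitudes.

\subsection{More loops}

Say that a differential module over a finite extension of $\C(\cP_n)$ has
{\em complexity at most $r$} if its composition factors are subquotients of tensor
products of modules of rank at most $r$. Multiple polylogarithms are solutions of modules
of complexity one. Elliptic polylogarithms and iterated integrals of modular forms lie in
the Picard--Vessiot fields of modules of complexity at most two. Iterated integrals built
from the periods of any fixed finite collection of families of varieties, pulled back
along arbitrary algebraic maps, have bounded complexity.

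\begin{cor}\label{unbounded}
Let $m\ge5$, $m(m-1)/2>r^2$ and $n\ge4m+4$. Then the germ $F$ of Theorem~\ref{main} does
not lie in the Picard--Vessiot field of any module of complexity at most $r$.
\end{cor}

\proof If a holonomic function lies in the Picard--Vessiot field of a module $M$, its
differential module belongs to the tensor category generated by $M$ (see \cite{PuSi}).
The module $\pi^*V_m$ is simple over every finite extension. It would therefore belong to
the tensor category generated by finitely many modules of rank at most $r$. Its Galois
group would be a quotient of a subgroup of a product of copies of ${\rm GL}_r$. By
Corollary~\ref{big}, its derived Lie algebra is simple, of dimension at least $m(m-1)/2$.
Such a Lie algebra is not a subquotient of a product of copies of $\mathfrak{gl}_r$.
\endproof

\section{Divergences and normalizations}\label{Divs}

The null Wilson loop has divergences at its cusps, which correspond to the infrared
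divergences of the amplitude. We comment on how little the argument depends on them,
and then remove them.

\subsection{Dimensional regularization}\label{DimReg}

In Schwinger parameters, the value of a diagram is a sum of integrals, over products of
simplices, of products of complex powers of polynomials. Properties (R1) and (R3) are
Fubini's theorem and differentiation with respect to a limit of integration. They persist
under analytic continuation in the exponents. Property (R4) expresses the convergence
proved in Lemma~\ref{trees}. Such integrals satisfy holonomic systems with coefficients
polynomial in $\epsilon$ (\cite{Ber}, \cite{KaKa}). Normalize an ordinary differential
operator $P(\epsilon)$ of the system so that $P(0)\ne0$. Then $P(0)$ maps each Laurent
coefficient to a combination of derivatives of the previous ones, which gives (R2).

If $n\ge4k$, the marked vertices can be chosen at least four steps apart. Points on sides
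$e_a^\pm$ and $e_b^\pm$ with $a\ne b$ then have squared distance with positive real part.
In this case (R3) and (R4) are applied only to integrals that converge absolutely in four
dimensions, by Lemma~\ref{trees}. All that is used about the divergent diagrams is (R1)
and (R2). At five loops this applies to every $n\ge24$.

\subsection{The remainder function}

In $\cN=4$ super Yang--Mills theory, the finite remainder function
$R_n=\sum\lambda^\ell R_n^{(\ell)}$ is obtained from $\log W_n$ by subtracting the
Bern--Dixon--Smirnov ansatz \cite{BDS} in its Wilson loop form. At each order this is a
constant plus a multiple of the one-loop term, with $\epsilon$ rescaled.

\begin{cor}\label{remainder}
The conclusions of Theorem~\ref{main} and of Corollaries~\ref{five} and~\ref{unbounded} hold
for $R_n^{(2m+1)}$. In particular, $R_n^{(5)}$ is not a multiple polylogarithm for any
$n\ge12$.
\end{cor}

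\proof The coefficient of $\lambda^{2m+1}$ in $\log W_n$ differs from $W_n^{(2m+1)}$ by a
polynomial in the $W_n^{(\ell)}$ with $\ell\le2m$. This polynomial and the subtracted term
are negligible, by Proposition~\ref{reduce} and Lemma~\ref{negl}.
\endproof

The same proof applies to $\exp R_n$, and after any redefinition of the coupling. The
duality between amplitudes and Wilson loops identifies $R_n$ with the remainder function
of the $n$-particle MHV amplitude. It was found in \cite{AlMal}, \cite{DKS}, \cite{BHT},
and derived to all orders for the integrands in \cite{MaSk}, \cite{CH}. It is a statement
of physics that we do not prove, and it is needed only to read
Corollary~\ref{remainder} as a statement about scattering amplitudes.

\end{document}
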